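\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newcommand{\E}{\mathbb E}
\newcommand{\ip}[2]{\langle #1,#2\rangle}

\title{Sampling graphs with prescribed degree correlations\\ in nearly linear time}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
The degree correlations of a network are recorded by its joint-degree matrix, which counts the edges between any two degree classes. Using this matrix as a null model requires uniformly random simple graphs that realize it. The algorithm of Bassler, Del Genio, Erd\H os, Mikl\'os and Toroczkai takes $O(NM)$ time in its construction stage, for $N$ nodes and $M$ edges, and its samples must be reweighted. We give an algorithm that, for every graphical joint-degree matrix, returns a realization whose law is within total variation distance $\varepsilon$ of uniform, in expected time $O(M\log^C(M/\varepsilon))$ for an absolute constant $C$. Nothing is assumed about the degrees, the density or the number of classes. The samples are independent and need no weights, and the running time is optimal up to the logarithmic factors.
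\end{abstract}

\section{Introduction}

To decide whether a feature of an observed network is significant, one compares the network with random graphs that share some of its basic statistics. The comparison is meaningful only if the law of these graphs is under control. For large networks, it is affordable only if drawing a graph costs little more than writing it down.

The most studied statistic is the degree sequence, for which one can either rewire a given graph or build a new one directly. Rewiring by edge swaps is now known to mix in polynomial time for all degree sequences. This was proved by Fu, Qin and Wang~\cite{FQW} for bipartite graphs and by OpenAI~\cite{OAI} for simple graphs. Direct constructions are much faster where they apply. For instance, Riordan and Wormald~\cite{RW} generate exactly uniform regular graphs of degree $O(\sqrt N)$ in linear expected time.

A finer statistic is the \emph{joint-degree matrix} (JDM), whose entry $J_{\alpha\beta}$ counts the edges joining nodes of degree $\alpha$ to nodes of degree $\beta$. The graphical JDMs are characterized in~\cite{PH,SP,CDEM}. Bassler \emph{et al}~\cite{BDEMT} sample their realizations in two stages. They first choose the \emph{degree spectrum} of each node, that is, its number of neighbours in each class, and then build a graph with these spectra. With $A$ degree classes, the stages cost $O(N^2A)$ and $O(NM)$. The output is biased, and they note that the broad distribution of the correcting weights makes averages converge slowly. Rewiring was studied experimentally in~\cite{SP}. The published polynomial mixing bounds cover balanced realizations~\cite{EMT} and JDMs with two classes~\cite{AK}. Even an optimal spectral gap would not by itself give a nearly linear algorithm. From a fixed starting graph, the resulting mixing bound contains the logarithm of the number of realizations, which can be of order $M\log N$.

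Here we show that every JDM can be sampled almost uniformly in nearly linear time. We begin with the right number of edges between all classes, and impose the degree constraints a few classes at a time. Each class is treated by recursive halving. We prove that the bias created at each step is so small that a short run of rewiring removes it. The main ingredient is an estimate, with polylogarithmic error in the exponent, of the probability that a class satisfies its degree constraints by chance. It rests on a recent covariance inequality of Cesari and Colomboni~\cite{CC}.

\section{Mathematical foundations}

\subsection{Instances and main result}

Greek indices denote classes and Latin indices denote nodes. An \emph{instance} consists of a partition of $N$ labelled nodes into classes $V_\alpha$ of sizes $n_\alpha$, and of an edge count $J_{\alpha\beta}$ for each \emph{block}. The block $\alpha\beta$ is the set of node pairs with one end in $V_\alpha$ and the other in $V_\beta$, where $\alpha=\beta$ is allowed, and its count does not exceed its size. The mean degree of $V_\alpha$ is $d_\alpha=(J_{\alpha\alpha}+\sum_\beta J_{\alpha\beta})/n_\alpha$, and the class is \emph{regular} in a graph if all its nodes have this degree. Each class is declared \emph{constrained} or \emph{free}, and $d_\alpha$ must be an integer for constrained classes.

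A \emph{realization} is a simple graph with the given counts in which all constrained classes are regular. Realizations exist: start from any graph with these counts, and move edge ends within each constrained class from nodes of excessive degree to nodes of deficient degree. We write $\mu$ for the uniform law on realizations. A graphical JDM is an instance in which all classes are constrained and $d_\alpha=\alpha\ge1$. Instances are given by their class sizes and their non-zero counts.

\begin{theorem}\label{main}
There are an absolute constant $C$ and a randomized algorithm with the following property. Given $0<\varepsilon<1/2$ and an instance with all classes constrained, the algorithm returns a realization whose law is within total variation distance $\varepsilon$ of $\mu$, in expected time
\[
O\Bigl(\Bigl[N+M+\bigl(\textstyle\sum_\alpha\sqrt{n_\alpha}\bigr)^2\Bigr]\log^C(N/\varepsilon)\Bigr).
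\]
For every graphical JDM, this time is $O(M\log^{C+1}(M/\varepsilon))$.
\end{theorem}

To treat sparse and dense blocks alike, call a node pair \emph{active} if it is an edge in a block of density at most $1/2$, or a non-edge in a denser block. Let $t_\beta(u)$ be the number of active pairs joining $u$ to $V_\beta$, and put
\[
T_{\alpha\beta}=\sum_{u\in V_\alpha}t_\beta(u),\qquad T_\alpha=\sum_\beta T_{\alpha\beta},\qquad \sigma_\alpha=1+T_\alpha/n_\alpha .
\]
Then $\sum_\alpha T_\alpha\le2M$ and $\sigma_\alpha\le N$.

Throughout, $\ell\ge2+\ln N$ is a confidence parameter, and an event is \emph{typical} if its probability is at least $1-e^{-\ell}$. The letter $L$ denotes a power of $\ell$ with an absolute exponent, which may change between occurrences, while $L_0,L_1,\dots$ denote fixed such powers. We write $X\prec Y$ if, for every $\ell$, typically $|X|\le LY$. Since $\ell$ can be replaced by a power of itself, such bounds hold simultaneously for $N^{O(1)}$ choices of indices. For the same reason, their failure probability can be reduced to $e^{-L_0}$ for any $L_0$ chosen beforehand.

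\subsection{Trades}

For $u\ne v$ in one class, let $S_{uv}$ be the set of other nodes adjacent to exactly one of them, and let $s_{uv}=|S_{uv}|$. If $s_{uv}=0$, then $u$ and $v$ are \emph{twins}. This means that exchanging them is an automorphism, so twins form equivalence classes.

A \emph{trade}~\cite{CBS} reassigns the nodes of $S_{uv}$ to $u$ and $v$ uniformly at random, subject to an even split if the class is constrained. Its possible outcomes form a \emph{fibre}, and under $\mu$ the graph is uniform in its fibre. We encode a fibre by signs on $S_{uv}$. These are independent, or independent and conditioned on having sum zero, an event of probability at least $1/N$. By Hoeffding's inequality, any $m$ signs selected by the fibre have sum $\prec\sqrt m$.

\begin{lemma}\label{typ}
Under $\mu$, the following hold for distinct nodes $u,v\in V_\alpha$.
\begin{enumerate}
\item[(a)] $t_\beta(u)-T_{\alpha\beta}/n_\alpha\prec1+(T_{\alpha\beta}/n_\alpha)^{1/2}$.
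\item[(b)] $s_{uv}\prec\sigma_\alpha\prec1+s_{uv}$.
\item[(c)] Let $V_\alpha$ be constrained and $\min(n_\alpha,T_\alpha)\ge L$. Typically, whenever $s_{uv}=4$, at least $\min(n_\alpha,T_\alpha)/L$ nodes of $V_\alpha$ lie outside the twin classes of $u$ and $v$.
\end{enumerate}
\end{lemma}

\begin{proof}
Write $n,T,\sigma$ for $n_\alpha,T_\alpha,\sigma_\alpha$. The bound on signs gives $t_\beta(u)-t_\beta(v)\prec(t_\beta(u)+t_\beta(v))^{1/2}$ for all $u,v$. Comparing the largest value with the smallest proves (a). The same argument for $\sum_\beta t_\beta$ gives $s_{uv}\prec\sigma$. For a third node $x$, the difference $s_{ux}-s_{vx}$ is, up to $O(1)$, a difference of two sums of signs on $S_{uv}$. Hence any two of the numbers $s_{uv}$ differ by $\prec\sqrt\sigma$. To finish (b), it suffices to bound their average from below. Now
\[
\sum_{u<v}s_{uv}=\sum_wt_\alpha(w)\bigl(n-\mathbf 1_{w\in V_\alpha}-t_\alpha(w)\bigr).
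\]
If $n\ge L_1$ for a large enough $L_1$, then typically every $t_\alpha(w)$ is at most $2n/3$ by (a), which is trivial for singleton classes. The sum is then at least $nT/4$.

Suppose $n<L_1$. Call a node outside $V_\alpha$ \emph{split} if it has both a neighbour and a non-neighbour in $V_\alpha$. Call a pair of nodes in another class \emph{mixed} if there are both edges and non-edges between it and $V_\alpha$. Fix a matching made of pairs inside the other classes, and trade its pairs in turn. This preserves $\mu$ and the set of mixed pairs. Given the past, each mixed pair ends with a split node with probability at least $1/2$. Thus, if the matching has $X$ mixed pairs, it typically contains at least $X/4-L$ split nodes.

If the block $\alpha\beta$ has density $p$, at least a fraction $2p(1-p)\ge T_{\alpha\beta}/(nn_\beta)$ of the pairs in $V_\beta$ are mixed. Indeed, two independent entries of the block differ with that probability, and their ends in $V_\beta$ can be placed in a uniform pair. Partition the pairs of each $V_\beta$ into at most $n_\beta$ matchings of size $\lfloor n_\beta/2\rfloor$. Select one from each class using a common uniform variable in $[0,1]$. This produces at most $N$ different matchings, and we apply the previous bound to all of them. A singleton class with $T_{\alpha\beta}>0$ is itself split. Averaging, there are typically at least $(T-T_{\alpha\alpha})/(12n)-L$ split nodes. Since $T_{\alpha\alpha}/n\le n<L_1$, (b) follows.

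For (c), if a twin class misses only $m$ nodes of $V_\alpha$, then typically $nT/4\le\sum s_{uv}\le Lmn\sigma$. So typically every twin class misses at least $z=\min(n,T)/L_2$ nodes, and we may assume $z\ge100\ell$. Consider a graph with this property in which $s_{uv}=4$ and fewer than $z/10$ nodes lie outside the two twin classes. Both have at least $0.9z$ nodes, so by symmetry neither meets $S_{uv}$. Put $j=\lfloor z/20\rfloor$. List $j$ further twins of $u$ and $j$ of $v$, in at least $(z/2)^{2j}$ ways, and let corresponding nodes exchange one neighbour in $S_{uv}$. The old graph is determined by the new one, by $u,v$ and by the lists. In the new graph, the listed nodes are among the at most $z/5$ nodes outside the two twin classes. The graphs considered therefore have probability at most $N^2(2/5)^{2j}\le e^{-\ell}$.
\end{proof}

In the \emph{trade process}, each pair in $V_\alpha$ trades in continuous time at rate
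\begin{equation}\label{rates}
\rho_\alpha=\begin{cases}\min\{1,\Lambda/n_\alpha\}&\text{if $V_\alpha$ is free},\\
\min\{1,\Lambda/\min(n_\alpha,T_\alpha)\}&\text{if $V_\alpha$ is constrained},\end{cases}
\end{equation}
where $\Lambda/0=\infty$. The process is reversible for $\mu$, and we denote its generator by $-H$. A function is \emph{symmetric} if it is invariant under relabelling within classes.

\begin{theorem}\label{relax}
If $\Lambda$ is a sufficiently large fixed power of $\ell$, then every symmetric $f$ with $|f|\le e^\ell$ satisfies $\|e^{-15\ell H}f-\E_\mu f\|_{L^2(\mu)}\le e^{-\ell}$.
\end{theorem}

The proof is in Appendix~\ref{app}. The theorem is useful only if the initial law already has a moderate density with respect to $\mu$. The rest of this section supplies such laws.

\subsection{The probability that a class is regular}

Let $V_\alpha$ be free, with $d_\alpha$ an integer. Its \emph{context} consists of the edges not meeting it, and of the number $c_w$ of neighbours in $V_\alpha$ of each outside node $w$. Given the context, the edges meeting $V_\alpha$ form a uniform realization of a \emph{one-class instance}, in which all the other classes are free singletons with no edges among them. Let $P_\alpha=P(c)$ be the conditional probability that $V_\alpha$ is regular. By unimodality of the binomial coefficients in each fibre, the constant degree vector is the most likely one. Hence
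\begin{equation}\label{crude}
P(c)\ge N^{-n_\alpha}.
\end{equation}

Consider a one-class instance with $n$ nodes of mean degree $d$ and $J$ inner edges. Its \emph{density vector} $p$ has a coordinate $c_w/n$ for each singleton, and $n-1$ \emph{inner} coordinates equal to $p_0=J/\binom n2$. It lies in the polytope $\{p\in[0,1]^{N-1}:\sum p_j=d\}$. For any $p$ in this polytope, let $B_p$ be the product Bernoulli law with mean $p$. Let $\pi_p$ be the law of maximum entropy with mean $p$ on the $0/1$ vectors of sum $d$. With $h$ the binary entropy, define
\[
I(p)=\mathrm{KL}(\pi_p\|B_p)=\sum_jh(p_j)-\mathrm{Ent}(\pi_p),\qquad v_j=p_j(1-p_j),\qquad W(p)=\sum_jv_j .
\]
The function $I$ is non-negative, continuous and invariant under permuting coordinates. Coordinates equal to $0$ or $1$ can be deleted, and we do so when taking derivatives. Then $\pi_p$ is a product law conditioned on its sum, and its coordinates are pairwise negatively correlated (see~\cite{CC}). Cesari and Colomboni~\cite[Theorem 1.1]{CC}, proving a conjecture of Anari, Haqi and Ma~\cite{AHM}, showed that the covariance matrix $\Sigma$ of any such law satisfies
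\begin{equation}\label{cc}
\Sigma\succeq D-vv^{\mathsf T}/W,\qquad D=\mathrm{diag}(v).
\end{equation}

\begin{lemma}\label{concave}
The function $I$ is concave. If $\sum_j x_j=0$, then $x^{\mathsf T}\nabla^2I(p)\,x\ge-\|x\|_1^2/W(p)$.
\end{lemma}

\begin{proof}
By the usual duality for exponential families,
\[
x^{\mathsf T}\nabla^2I\,x=\max_y\,(2x\cdot y-y^{\mathsf T}\Sigma y)-x^{\mathsf T}D^{-1}x .
\]
Adding a constant to $y$ changes nothing, so we may require $v\cdot y=0$. Then \eqref{cc} gives $y^{\mathsf T}\Sigma y\ge y^{\mathsf T}Dy$, and the right side is at most $0$. The matrix $\Sigma-D+vv^{\mathsf T}/W$ is positive semidefinite with diagonal entries $v_j^2/W$, so its $ij$ entry is at most $v_iv_j/W$ in absolute value. Taking $y=D^{-1}x$ gives the lower bound.
\end{proof}

Maximum entropy estimates are familiar in the enumeration of binary matrices~\cite{Bar}. Without an inner block, the lower bound in the next theorem is of the type proved by Gurvits~\cite{Gur}. We need both bounds, with an error that does not grow like $n$.

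\begin{theorem}\label{formula}
Every one-class instance with integer mean degree satisfies
\[
\ln P(c)=-nI(p)+O(\ln^2(2N)).
\]
\end{theorem}

\begin{proof}
Reveal degree spectra node by node, as in~\cite{BDEMT}, turning each revealed node into a singleton. With $m$ nodes left, we have a one-class instance with density vector $p^{(m)}$ and $J_m$ inner edges. For the next node we reveal its adjacencies to the singletons, and its number $r_0$ of neighbours among the other $m-1$ nodes. Encode this as a $0/1$ vector $r$, placing $r_0$ ones on the inner coordinates by an independent uniform choice. The new singleton takes over one inner coordinate, so the length of the density vector does not change.

Put $N_m=\binom m2$. Let $b_m\in[1/(N_m+1),1]$ be the probability that a binomial variable with $N_m$ trials and mean $J_m$ equals $J_m$. When the class is free, a feasible $r$ has conditional probability
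\begin{equation}\label{step}
F_m(r)=B_{p^{(m)}}(r)\,\frac{b_{m-1}}{b_m}\,e^{-k_m},\qquad
k_m=N_{m-1}\,\mathrm{kl}\bigl(p_0^{(m-1)}\big\|p_0^{(m)}\bigr)\ge0 .
\end{equation}
Here $\mathrm{kl}$ is the Bernoulli relative entropy, and $k_2=0$. The last node is deterministic, and $I(p^{(1)})=0$. Put $x=p^{(m-1)}-p^{(m)}$. On old singletons, $x_w=-(r_w-p_w^{(m)})/(m-1)$. With $\xi=r_0-(m-1)p_0^{(m)}$, the new singleton has $x=\xi/(m-1)$, and the $m-2$ remaining inner coordinates have $x=-\xi/N_{m-1}$.

\emph{Lower bound.} By \eqref{crude} we may assume $n>16$. For $m=n,\dots,17$, draw $r$ from $\pi_{p^{(m)}}$, and stop if it is infeasible. If $p_0^{(m)}\le1/2$, infeasibility means $r_0>J_m\ge1$. Negative correlation gives $\E\, r_0(r_0-1)\le(2J_m/m)^2$, so this has probability at most $4/m^2$. The case $p_0^{(m)}>1/2$ follows by complementation. Thus we stop early with probability at most $1/4$.

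The inequality $\mathrm{kl}(a\|b)\le(a-b)^2/(b(1-b))$ and negative correlation bound the expectation of $k_m$ over feasible steps by $2/(m-2)$. Hence, with probability at least $1/2$, all steps are feasible and $\sum k_m=O(\ln N)$. The gradient of $I$ at $p^{(m)}$ is constant on the inner coordinates, on which $x$ sums to $-\xi/(m-1)$. So concavity gives
\begin{align*}
\ln\frac{\pi_{p^{(m)}}(r)}{B_{p^{(m)}}(r)}
&=I(p^{(m)})+\nabla I(p^{(m)})\cdot(r-p^{(m)})\\
&=I(p^{(m)})-(m-1)\nabla I(p^{(m)})\cdot x\ \le\ mI(p^{(m)})-(m-1)I(p^{(m-1)}).
\end{align*}
This telescopes. Changing measure by \eqref{step}, and using \eqref{crude} for the last $16$ nodes, we obtain $P(c)\ge N^{-O(1)}e^{-nI(p)}$.

\emph{Upper bound.} Now condition the class on being regular. The relative entropy of the revealed sequence with respect to its free law is $-\ln P(c)$. Given the past, $r$ has sum $d$ and, by symmetry, mean $p^{(m)}$. The chain rule and \eqref{step} give
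\[
-\ln P(c)\ge\sum_{m=1}^n\E I(p^{(m)})+\ln b_n .
\]
It therefore suffices to prove that, given the past and with $p$ now denoting $p^{(m)}$,
\begin{equation}\label{drift}
\E I(p+x)\ge I(p)-O(m^{-2}\ln N).
\end{equation}
Coordinates equal to $0$ or $1$ do not move, so we may assume $W(p)>0$.

We use Stein's method of exchangeable pairs. Let $u$ be the next node. For each other remaining node $v$, perform each of the $(s_{uv}/2)^2$ exchanges of one neighbour between $u$ and $v$ at rate $1/s_{uv}$. This process is reversible, and moves each node of $S_{uv}$ at rate $1/2$. The average spectrum of the $m$ nodes is fixed, so the drift of $x$ is $-mx/2$. Consequently, for any vector function $g$,
\[
\E[g(x)\cdot x]=\frac1m\,\E\sum_{\text{exchanges}}\text{rate}\times(\Delta g\cdot\Delta x).
\]
Each exchange has $\|\Delta x\|_1\le4/(m-1)$. Also $\E s_{uv}\le2\sum_j\min(p_j,1-p_j)\le4W(p)$, so the mean total rate is at most $(m-1)W(p)$. Take $g(x)=\nabla I(p+tx)$ with $0\le t<1$. As $W$ is concave and non-negative, it is at least $(1-t)W(p)$ on the segments involved. Lemma~\ref{concave} yields
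\[
\frac{d}{dt}\E I(p+tx)\ge-\frac{16}{m(m-1)(1-t)}.
\]
Integrate up to $t=1-\eta$, where $\eta=N^{-6}$. Since $\mathrm{Ent}(\pi_p)$ is concave in $p$ and lies in $[0,N]$, passing from $t=1-\eta$ to $t=1$ lowers $I$ by at most $N(h(\eta)+\eta)$. This proves \eqref{drift}.
\end{proof}

\subsection{Dependence on the context}

With many classes we need finer information, namely that $P_\alpha$ is nearly constant when $\sigma_\alpha$ is large. Write $\sigma(c)$ for the value of $\sigma_\alpha$ in the one-class instance.

\begin{lemma}\label{even}
Let $\delta=c_i-c_j\ge2$, and obtain $c'$ from $c$ by moving one unit from $c_i$ to $c_j$. Then
\[
1-\frac{L\delta}{n\,\sigma(c)}\le\frac{P(c')}{P(c)}\le1 .
\]
\end{lemma}

\begin{proof}
By complementation, assume $n-c_j\ge n/2$. Given the neighbourhoods of $i$ and $j$, the probability that the class is regular is a function $R(k)$ of their overlap $k$. The function is the same for $c$ and $c'$.

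Draw independent sets of sizes $c_i-1$ and $c_j$, and let $z$ nodes lie in neither. Adding a random new node to the first set leaves the overlap unchanged with probability $z/(n-c_i+1)$. For the second set this probability is $z/(n-c_j)$. So the overlaps $k$ for $c$ and $k'$ for $c'$ can be coupled with $k'\in\{k,k+1\}$ and $\Pr(k'=k+1\mid k)\le2\delta/n$.

Under $c$, at least two nodes $u,v$ are adjacent to exactly one of $i,j$. Let $s'=|S_{uv}\setminus\{i,j\}|$. Comparing $\binom{s'}{s'/2-1}$ with $\binom{s'}{s'/2}$ in each fibre of the graph without $i,j$ gives
\[
R(k)-R(k+1)=R(k)\,\E\Bigl[\frac2{s'+2}\Bigm|k,\ \text{regular}\Bigr],
\]
both sides being zero if $R(k)=0$. Average over $k$, and apply Lemma~\ref{typ}(b) to the constrained one-class instance.
\end{proof}

\begin{lemma}\label{weights}
In any instance, consider $k$ free classes with integer mean degrees and $\sigma_\alpha\ge\sigma\ge1$. Put $y_\alpha=\ln(P_\alpha/\E_\mu P_\alpha)$. Then, under $\mu$,
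\[
y_\alpha\prec\sigma^{-1/2},\qquad\frac1k\sum_\alpha y_\alpha\prec\frac1{\min(k,\sigma)} .
\]
\end{lemma}

\begin{proof}
Let $P^0_\alpha$ be the value of $P_\alpha$ when the $c_w$ differ by at most $1$ within each class. Put $\varphi_\alpha=\ln(P_\alpha/P_\alpha^0)$, which vanishes if $n_\alpha=1$. By Lemma~\ref{even} and \eqref{crude}, $0\le\varphi_\alpha\le n_\alpha\ln N$.

\emph{Step 1: $\varphi_\alpha\prec1$, whether or not $V_\alpha$ is constrained.} This is clear unless $n_\alpha\sigma_\alpha\ge L_1$, with $L_1$ large. The average of the $s_{uv}$ is at most $2\sigma(c)$. So, by Lemma~\ref{typ}, typically $\sigma(c)\ge\sigma_\alpha/L$, and the $c_w$ differ by at most $L\sqrt{n_\alpha}$ within each class. Moves as in Lemma~\ref{even} within a class preserve both properties. Each lowers $\|c\|_2^2$ by at least $\delta$, and its relative effect on $P$ is at most $1/2$ by the choice of $L_1$. Hence any $\tilde c$ reached from a typical $c$ by such moves satisfies
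\begin{equation}\label{quad}
0\le\varphi_\alpha(c)-\varphi_\alpha(\tilde c)\le L\,\frac{\|c\|_2^2-\|\tilde c\|_2^2}{n_\alpha\sigma_\alpha}.
\end{equation}
The numerator is at most $\sum_{\beta\ne\alpha}\sum_{w\in V_\beta}(t_\alpha(w)-T_{\alpha\beta}/n_\beta)^2$. The inner sum is $\prec T_{\alpha\beta}$ by Lemma~\ref{typ}(a); when $T_{\alpha\beta}<n_\beta$, bound it by $T_{\alpha\beta}\max_{w\in V_\beta}t_\alpha(w)$. As $T_\alpha\le n_\alpha\sigma_\alpha$, the claim follows.

\emph{Step 2: $f=\sum_\alpha\varphi_\alpha$ satisfies $f-\E f\prec\sqrt{k/\sigma}+k/\sigma$.} By Step~1, we may assume that $\sigma$ exceeds any fixed power of $\ell$, so that \eqref{quad} applies. Run the stationary process $(X_t)_{t\le\tau}$ of Theorem~\ref{relax}, with a large power $\ell'$ of $\ell$ in place of $\ell$ and with $\tau=15\ell'$. We claim that, with probability at least $1-e^{-\ell'}$, the squared jumps of $f$ sum to at most $Lk/\sigma$. A union bound lets us assume that all visited states are typical.

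Consider a trade of $u,v\in V_\beta$, which does not change the context of $V_\beta$. For $\alpha\ne\beta$, put $m_\alpha=|S_{uv}\cap V_\alpha|$. On the fibre, $\varphi_\alpha$ depends only on these $m_\alpha$ signs. Since $(c_u-c_v)^2\prec m_\alpha$, \eqref{quad} shows that it typically exceeds its value at $|c_u-c_v|\le1$ by at most $Lm_\alpha/(n_\alpha\sigma_\alpha)$. Truncate the excesses at these levels. They are independent when the signs are, so Hoeffding's inequality, applied before and after the trade, gives
\[
(\Delta f)^2\le L\sum_\alpha\frac{m_\alpha^2}{n_\alpha^2\sigma_\alpha^2}\le L\sum_\alpha\frac{m_\alpha}{n_\alpha\sigma_\alpha^2}.
\]
Suppose $V_\beta$ is free or $T_\beta\ge n_\beta$. The sum of $m_\alpha$ over its trades has increments at most $T_{\alpha\beta}$ and conditional growth rate at most $\rho_\beta n_\beta T_{\alpha\beta}\le\Lambda T_{\alpha\beta}$. By a Chernoff bound, it is typically at most $LT_{\alpha\beta}$.

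Otherwise $\sigma_\beta<2$ and $s_{uv}\prec1$. Then $(\Delta f)^2\le L\sum(n_\alpha\sigma_\alpha)^{-2}$, summed over those $\alpha$ for which $\varphi_\alpha$ changes. A change requires $t_\alpha(u)$ and $t_\alpha(v)$ to be both positive before the trade, or both positive after it. Trades of the first kind have rate at most $\rho_\beta T_{\alpha\beta}^2\le\Lambda T_{\alpha\beta}$, and those of the second kind are their time reversals. So typically there are at most $LT_{\alpha\beta}$ of them.

In both cases, $V_\beta$ contributes at most $L\sum_\alpha T_{\alpha\beta}/(n_\alpha\sigma_\alpha^2)$. Summing over $\beta$ proves the claim.

As in~\cite{LZ}, $2(f(X_\tau)-f(X_0))$ is the difference between the final values of the martingale $f(X_t)-f(X_0)+\int_0^tHf(X_s)\,ds$ and of its analogue for the reversed process. Both have quadratic variation $\sum(\Delta f)^2$. For $q=2\lceil\ell\rceil$, the inequalities of Jensen and Burkholder~\cite{Bur} give
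\[
\|f-e^{-\tau H}f\|_q\le\|f(X_\tau)-f(X_0)\|_q\le q\,\Bigl\|\bigl(\textstyle\sum(\Delta f)^2\bigr)^{1/2}\Bigr\|_q\le L\sqrt{k/\sigma}.
\]
The exceptional event contributes at most $1/N$ when $\ell'$ is large, because $0\le f\le N\ln N$ and the number of trades is Poisson with mean at most $N^2\tau$. Theorem~\ref{relax} and the same bound on $f$ give $\|e^{-\tau H}f-\E f\|_q\le1/N$. Markov's inequality completes the step.

\emph{Step 3: normalization.} Take $\ell=2+\ln N$. Weighting by $e^{\varphi_\alpha}$ gives the law of the context when $V_\alpha$ is constrained. So, by Step~1, an event $\{\varphi_\alpha\le L_2\}$ carries all but a fraction $e^{-\ell}$ of $\E e^{\varphi_\alpha}$. We claim that
\[
0\le\ln\E e^{\varphi_\alpha}-\E\varphi_\alpha\le L/\sigma .
\]
This is now clear unless $\sigma$ exceeds a large power of $\ell$. In that case, Step~2 with $k=1$ gives $|\varphi_\alpha-\E\varphi_\alpha|\le L/\sqrt\sigma\le1$ outside an event of probability $e^{-L_2}N^{-3}$. The claim follows from $e^z\le1+z+z^2$ for $|z|\le1$. Combining it with Step~2, for one class and for all $k$, proves the lemma.
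\end{proof}

\section{The algorithm}

\subsection{Description}

Fix $\ell=C_0\ln(N/\varepsilon)$ with $C_0$ a large constant, and let $L_0,L_1$ be sufficiently large powers of $\ell$. To \emph{relax} a realization, relabel each class uniformly at random and run the process of Theorem~\ref{relax}, with $L_1$ in place of $\ell$.

The algorithm has two parts. The first, \textsc{Regularize}, samples a one-class instance whose class $U$ is constrained, with $n$ nodes of degree $d$:
\begin{enumerate}
\item If $n=1$, return the only realization.
\item Divide $U$ into $U_1$ and $U_2$, of sizes $\lfloor n/2\rfloor$ and $\lceil n/2\rceil$. Draw the block counts of this finer partition from their law when $U$ is free, conditioned on the event $\mathcal E$ that the degrees in $U_1$ sum to $|U_1|d$.
\item Draw the block between $U_1$ and $U_2$ uniformly, given its count.
\item Resample the edges meeting $U_1$ by calling \textsc{Regularize} in its context. Then do the same for $U_2$.
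\item Relax the result as a realization of the original one-class instance.
\end{enumerate}
The second part assembles the graph:
\begin{enumerate}
\item Declare all classes free and all blocks undrawn.
\item Group together the classes with $n\le n_\alpha<2n$ and $\sigma\le\sigma_\alpha<2\sigma$, where $n$ and $\sigma$ are powers of $2$. Treat the groups in increasing order of $n\sigma^2$.
\item While the current group has $k>0$ free classes, perform a \emph{batch}:
\begin{enumerate}
\item Choose $b=\max\{1,\lfloor\min(k,\sigma)/L_0\rfloor\}$ of these classes in turn, uniformly without replacement.
\item For each of them, draw uniformly the undrawn blocks that meet it, call \textsc{Regularize} in its context, and declare it constrained.
\item Relax the drawn blocks, treating the undrawn ones as empty.
\end{enumerate}
\end{enumerate}
Resampling a class in its context preserves all block counts and all degrees outside the class. The output is therefore always a realization.

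\subsection{Sampling weights}

Weights enter the analysis, but the algorithm never computes them. Let $G_0$ have law $\mu$, and fix distinct free classes $\alpha_1,\alpha_2,\dots$ with integer mean degrees. Obtain $G_i$ from $G_{i-1}$ by resampling $V_{\alpha_i}$ exactly uniformly in its context, subject to its being regular. Conditioning on the context and using induction gives, for every function $\psi$,
\begin{equation}\label{identity}
\E\Bigl[\psi(G_i)\prod_{t\le i}P_{\alpha_t}(G_{t-1})\Bigr]=\E_\mu\bigl[\psi\,\mathbf 1\{V_{\alpha_1},\dots,V_{\alpha_i}\text{ are regular}\}\bigr].
\end{equation}
Thus a lower bound on the weights is an upper bound on the density of $G_i$. If a law is at most $e^{L_1}\mu$ after removing mass $\eta$, then by Theorem~\ref{relax} relaxing brings it within distance $\eta+e^{-\ell}$ of $\mu$.

\begin{lemma}\label{one}
The output of \textsc{Regularize} is within distance $O(ne^{-\ell})$ of uniform.
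\end{lemma}

\begin{proof}
We first show that $\Pr(\mathcal E)\ge N^{-2}$ when $U$ is free. Let $Y$ be the degree sum of $U_1$ minus $|U_1|d$, so that $\E Y=0$. The number of ways to move one edge end from $U_1$ to $U_2$, minus the number in the opposite direction, is $\sum_{u\in U_1,v\in U_2}(\deg u-\deg v)=nY$. Sum this over the graphs with $Y>0$. All moves cancel against their inverses, except those ending at $Y=0$. Hence $n\E Y_+\le n^2N\Pr(\mathcal E)/4$. Since $\E Y_+\ge(1-\Pr(\mathcal E))/2$, the bound follows.

Suppose that the two recursive calls are exact, and let $p',p''$ be their density vectors. Like $p$, each has $n-1$ coordinates coming from $U$, and has sum $d$. Replace these $n-1$ coordinates by their average in each vector. The mean of the two resulting vectors, with weights $|U_1|$ and $|U_2|$, is exactly $p$. By concavity and permutation invariance,
\[
|U_1|\,I(p')+|U_2|\,I(p'')\le nI(p)
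\]
for every outcome. Theorem~\ref{formula} gives $P_{U_1}P_{U_2}\ge e^{-O(\ln^2N)}P_U$. Apply \eqref{identity} to each refined instance and average over step~2. The law before step~5 has density at most $P_U/(\Pr(\mathcal E)\min P_{U_1}P_{U_2})\le e^{L_1}$ with respect to the uniform law. So step~5 leaves an error of at most $e^{-\ell}$. The errors of the fewer than $2n$ calls add up.
\end{proof}

Now consider a batch. For any set of constrained classes, the blocks between free classes are uniform under $\mu$ and independent of the other blocks. Postponing their drawing therefore changes nothing. Suppose that the batch starts from the exact law $\mu$ and that its calls to \textsc{Regularize} are exact. Let $\mu_i$ be the uniform law after its first $i$ classes are constrained. Put $Z_i=\sum_{t\le i}y_{\alpha_t}(G_{t-1})$, where $y_{\alpha_t}$ is defined with respect to $\mu_{t-1}$. By \eqref{identity}, given the chosen classes,
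\begin{equation}\label{dom}
\E[\psi(G_i)e^{Z_i}]=\E_{\mu_i}\psi .
\end{equation}

If $b=1$, then typically $Z_1\ge-L$ by Lemma~\ref{weights}. If $b>1$, stop as soon as $Z_i<-1$, or $G_i$ violates the bounds of that lemma for the remaining classes of the group. There are at least $k/2$ such classes. By \eqref{dom}, a violation with $Z_i\ge-1$ has probability at most $e^{1-\ell}$. Before stopping, the increments of $Z$ are at most $L/\sqrt\sigma$ in absolute value. Because the next class is chosen uniformly, their conditional means are at least $-L/\min(k,\sigma)$. By Azuma's inequality, the stopped process typically stays above
\[
-\frac{Lb}{\min(k,\sigma)}-L\sqrt{b/\sigma},
\]
which exceeds $-1$ when $L_0$ is large enough.

In both cases, $Z_b\ge-L_1$ outside an event of probability $O(Ne^{-\ell})$. By \eqref{dom}, the distance from $\mu_b$ after relaxing is $O(Ne^{-\ell})$ on average over the chosen classes. These choices do not depend on the graph, so the errors of the batches add up, together with those of Lemma~\ref{one}. The total is $O(N^2e^{-\ell})\le\varepsilon/2$.

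\subsection{Computational complexity}

We store only active pairs, in balanced search trees. Random choices and clocks are generated to $L$ bits, which contributes a further error of at most $\varepsilon/2$.

A trade takes time proportional, up to a factor $L$, to the number of active pairs at its two nodes. Trades with no active pairs are skipped. To do this, let each node of $V_\alpha$ that has an active pair propose a uniform partner at rate $\rho_\alpha(n_\alpha-1)$. Accept with probability $1/2$ if the partner also has one, and always otherwise. Likewise, only nodes with active pairs need new labels. By \eqref{rates}, the expected cost of relaxing is at most
\begin{equation}\label{cost}
L\sum_\alpha(1+\rho_\alpha n_\alpha)T_\alpha\le L\Bigl(\sum_\alpha T_\alpha+\sum_{\alpha\text{ constrained}}n_\alpha\Bigr).
\end{equation}

Consider step~2 of \textsc{Regularize}, and let $T$ be the value of $T_\alpha$ for $U$. Before conditioning, the counts from the singletons to $U_1$ are independent hypergeometric variables, and the non-constant ones have ranges of total size $O(T)$. The three inner counts form an independent multivariate hypergeometric variable. Apart from mass $e^{-10\ell}$, it takes $O(\ell(1+T))$ values, by Hoeffding's inequality.

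Tabulate these laws from the ratios of consecutive terms. Compute the laws of their partial contributions to the degree sum along a balanced binary tree, by fast integer convolution, always rounding down to $O(\ell)$ bits. Then sample from the root downwards, conditioning on $\mathcal E$. If mass $\eta$ is lost in total, no outcome receives more than $\Pr(\mathcal E)/(\Pr(\mathcal E)-\eta)$ times its correct probability. Since $\Pr(\mathcal E)\ge N^{-2}$, the error can be made $O(e^{-\ell})$, and the counts are always feasible.

Thus one call costs $L(n+T)$, apart from its recursive calls. The values of $T$ in those two calls sum to at most $T$, since redefining the active pairs block by block can only reduce their number. The depth is logarithmic, so \textsc{Regularize} costs $L(n+T)$ in all. Its calls for all classes, together with the drawing of the blocks, cost $L(N+M)$.

It remains to count the relaxations that end the batches. By \eqref{cost}, each costs $L\sum n_\beta\sigma_\beta$, summed over the classes constrained so far. There are $O(\ln^2N)$ groups, and a group of $k$ classes needs at most $L(1+k/\sigma)$ batches. Write $\beta\preceq\alpha$ if the group of $\beta$ does not come after that of $\alpha$. In that case $n_\beta\sigma_\beta^2\le8n_\alpha\sigma_\alpha^2$. The total cost is therefore at most
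\[
L(N+M)+L\sum_\alpha\sum_{\beta\preceq\alpha}\frac{n_\beta\sigma_\beta}{\sigma_\alpha}\le L\Bigl[N+M+\sum_{\alpha,\beta}\sqrt{n_\alpha n_\beta}\Bigr].
\]
For a JDM we have $N\le2M$, and the Cauchy--Schwarz inequality gives
\[
\Bigl(\sum_\alpha\sqrt{n_\alpha}\Bigr)^2\le\Bigl(\sum_\alpha\alpha n_\alpha\Bigr)\sum_{\alpha=1}^{N}\frac1\alpha\le2M(1+\ln N).
\]
This completes the proof of Theorem~\ref{main}.

\section{Conclusions}

Graphs with any prescribed JDM can be sampled almost uniformly at a cost within polylogarithmic factors of the size of the output. In particular, this holds for regular and biregular graphs of every density. Theorem~\ref{main} also allows different classes to have the same degree, so it covers null models in which the classes record node attributes as well.

The samples are not exactly uniform, although the error can be made smaller than any power of $1/M$ at polylogarithmic cost. We do not know whether exact uniformity is possible for every JDM in nearly linear expected time. The exponent $C$ given by the proof is large and has not been optimized, and we make no claim about performance in practice.

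\appendix
\section{Relaxation of the trade process}\label{app}

We prove Theorem~\ref{relax} by Caputo's method of squaring the generator~\cite{Cap}, which was applied to trades in~\cite{FQW,OAI}. The encoding of triples and the structure of the interaction between disjoint pairs come from those two papers. We need stronger constants, which are available because trading nodes belong to the same class.

For a pair $A$ within a class, let $E_A$ be the average over its fibres, $Q_A=1-E_A$, and $\rho_A$ its rate. Then $H=\sum_A\rho_AQ_A$, and $H$ preserves symmetric functions. Below, $f$ is symmetric.

\subsection{Connectivity}

Trades connect all realizations, by a variant of the argument in~\cite{CDEM}. Take a class with at least two nodes, and write its spectra as the rows of a matrix. If $u$ has more neighbours than $v$ in some class, one of them can be moved from $u$ to $v$. If $u$ and $v$ are constrained, compensate by the opposite move in a class where $v$ has more neighbours. When the first difference is at least $2$, this lowers the sum of squares of the entries. So we reach a matrix whose entries differ by at most $1$ in each column.

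Any two such matrices are connected by these moves. This is clear for a free class. For a constrained class it is Ryser's theorem~\cite{Rys} that $2\times2$ interchanges connect the binary matrices with given margins. Thus two realizations can be made to agree in the spectrum of one node. Make that node a singleton class and use induction.

\subsection{Overlapping pairs}

Fix three nodes of a class. Condition on the edges not meeting them, on the number of edges among them, and on the number of neighbours that each other node has among them. An outside node with one such neighbour is a \emph{particle}, placed at that neighbour. An outside node with two is a \emph{hole}, placed at the non-neighbour. An inner path counts as a particle at its centre, and a single inner edge as a hole at the node it misses.

The placement of these objects is uniform. In a constrained class it is subject to particles minus holes having the same value $\delta$ at all three nodes. Each $E_A$ is the conditional expectation given the objects at the third node. Call the triple \emph{exceptional} if its class is constrained and there are exactly two particles and two holes.

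\begin{lemma}\label{triple}
Conditionally on a non-exceptional triple, with $A$ and $B$ ranging over its pairs,
\[
\sum_{A\ne B}\ip{Q_Af}{Q_Bf}\ge\frac16\sum_A\|Q_Af\|^2 .
\]
\end{lemma}

\begin{proof}
Let $R_i$ be the set of objects at node $i$, and put $Kg(R_1)=\E[g(R_2)\mid R_1]$. A symmetric eigenfunction of $\sum_AE_A$ with non-zero eigenvalue has the form $\sum_ig(R_i)$ with $Kg=\kappa g$, and its eigenvalue is $1+2\kappa$. We show that $\kappa\le1/\sqrt6$ for non-constant $g$. The non-zero eigenvalues of $\sum_AQ_A$ on symmetric functions are then at least $2-2/\sqrt6>7/6$, and expanding its square gives the lemma.

In a free class the objects are independent, and the eigenvalues are $(-1/2)^j$ with $j\ge1$. In a constrained class, take a maximal family of disjoint transpositions $\tau_1,\dots,\tau_j$, each of two objects of the same kind, such that $\prod_l(1-\tau_l)g\ne0$. This function is again an eigenfunction. It vanishes unless the set contains exactly one object from each transposition. By maximality, it is invariant under permuting the unused objects of each kind. On sets containing the first object of every transposition, it is therefore a function $\phi(y)$ of the number $y$ of holes. For such an $R_1$,
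\[
\kappa\phi(y)=(-1)^j\,\E[\phi(Y);\ R_2\text{ contains the $j$ second objects}\mid R_1],
\]
where $Y$ counts the holes in $R_2$. Nodes $2$ and $3$ share $b$ holes, where $b+y$ is fixed, and $s=2b+2\delta$ objects. These are placed by $s$ signs of sum zero.

If two transpositions are of the same kind, the event has probability at most $1/4$. This covers $j\ge3$. If $j=2$ and the kinds differ, its probability is $s/(4(s-1))$, which is $1/2$ for $s=2$ and at most $1/3$ otherwise. When $s=2$, we have $\delta=0$, and on the event $R_2$ has exactly two objects. Since the triple is not exceptional, the next application of the formula has $s\ge4$. Applying the formula twice at a maximum of $|\phi|$ gives $\kappa^2\le1/6$.

If $j=1$, assume by symmetry that the two objects are particles. The event has probability $1/2$. Given it, $Y$ has weights $\binom bY\binom{b+2\delta-1}{Y+\delta-1}$ and mean $bs/(2(s-1))$. When $b$ increases by $1$, the likelihood ratio is increasing in $Y$, and the mean grows by $\frac12+\frac{2\delta-1}{2(s^2-1)}\le\frac23$. A monotone coupling shows that the conditional expectation contracts Lipschitz constants by $2/3$. So $|\kappa|\le1/3$, unless $\phi$ is constant and $\kappa=-1/2$.

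If $j=0$, assume by symmetry that $\delta\ge0$. Then $Y$ has mean $b/2$ and weights $w(Y)w(b-Y)$, where $w(i)=1/(i!(i+\delta)!)$. The series $\sum_i w(i)z^i$ is a Bessel-type entire function of order $1/2$ with only negative zeros, so the matrix $(w(b-Y))$ has non-negative minors~\cite{Kar}. The Cauchy--Binet formula, applied to the three functions $1,Y,\phi(Y)$, shows that $K$ preserves convexity. Moreover, $\E Y^2=b^2/4+(s^2-4\delta^2)/(16(s-1))$, whose second difference in $b$ is
\[
\frac12+\frac{1-4\delta^2}{2(s-3)(s^2-1)}\le\frac8{15}\qquad(b\ge1).
\]
If $\phi$ is affine, then $\kappa=-1/2$. Otherwise scale it so that its largest absolute second difference is $2$. Both $y^2+\phi$ and $y^2-\phi$ are convex, and so $|\kappa|\le4/15$.
\end{proof}

In a constrained class, $Q_Af=0$ whenever $s_A\le2$, because the fibre consists of relabellings. In an exceptional triple, two of the $Q_Af$ can therefore be non-zero only if one node holds all four objects. They are then equal, and the other two nodes are twins. So, pointwise,
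\[
\sum_{A\ne B}Q_Af\,Q_Bf=\sum_A(Q_Af)^2\,\mathbf 1\{\text{the third node is a twin of a node of }A\}.
\]

On a constrained fibre with $s_A=4$, the function $Q_Af$ depends only on the division of $S_A$ into two pairs. It takes three values $x_1,x_2,x_3$, of sum zero. Each node that forms an exceptional triple with $A$ is a twin of a node of $A$ for exactly one division. Let $m_1\ge m_2\ge m_3$ count these nodes for the three divisions, and let $m_0=n_\alpha-2-m_1-m_2-m_3$. Then
\[
\sum_{i=1}^3(m_0+m_i)x_i^2\ge(m_0+m_2)(x_1^2+x_2^2)\ge\frac{n_\alpha-2-m_1}6\sum_{i=1}^3x_i^2 .
\]
Put $\gamma_A=(n_\alpha-2-m_1)/36$ on such fibres, and $\gamma_A=(n_\alpha-2)/6$ on all others. Summing over triples gives
\begin{equation}\label{overlap}
\sum_{|A\cap B|=1}\rho_A\rho_B\ip{Q_Af}{Q_Bf}\ge\sum_A\rho_A^2\,\E[\gamma_A(Q_Af)^2].
\end{equation}

\subsection{Disjoint pairs}

\begin{lemma}\label{disjoint}
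For any rates at most $1$ that are constant within classes,
\[
\sum_{A\cap B=\emptyset}\rho_A\rho_B\ip{Q_Af}{Q_Bf}\ge-\frac23\sum_A\rho_A\|Q_Af\|^2 .
\]
\end{lemma}

\begin{proof}
Condition on the edges that neither trade can change, on the numbers of neighbours of each other node in $A$ and in $B$, and on the number of edges between $A$ and $B$. Unless the last number is $2$, the two trades act on separate factors of a product space, and $\ip{Q_Af}{Q_Bf}\ge0$.

If it is $2$, there are three types of states: the two edges share a node of $A$, share a node of $B$, or form a matching. Let $\mathcal D$ be the last event, and let $\Pi$ average over each type. Let $F_{AB}$ be the projection onto functions that change sign when the two matchings are exchanged. Both $E_A$ and $E_B$ preserve functions of the type, so they commute with $\Pi$.

A function in the range of $E_B$ depends only on the outside neighbours of the two nodes of $A$ and on their numbers of neighbours in $B$. Averaging it with $E_A$ gives a function of the type. Hence $E_AE_B=E_BE_A=0$ on $\ker\Pi$. There $Q_AQ_B$ is a projection whose range contains that of $F_{AB}$. Also, the product of $Q_A\Pi f$ and $Q_B\Pi f$ vanishes outside $\mathcal D$. Using $ab\ge-(a^2+b^2)/2$ and Jensen's inequality, and removing the conditioning, we get
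\[
\ip{Q_Af}{Q_Bf}\ge\|F_{AB}f\|^2-\tfrac12(e_{AB}+e_{BA}),\qquad
e_{AB}=\E\bigl[\mathbf 1_{\mathcal D}\,\E(Q_Af\mid A\text{-fibre},\mathcal D)^2\bigr].
\]

It remains to show that $\sum_B\rho_B(e_{AB}-\|F_{AB}f\|^2)\le\frac23\E g^2$ on each $A$-fibre, where $g=Q_Af$. Let $s=s_A$, and let $\zeta$ be the signs. Only pairs $B=\{w,x\}\subseteq S_A$ contribute. For them, $\mathcal D=\{\zeta_w\ne\zeta_x\}$ and $e_{AB}=(\E[g\zeta_w\zeta_x])^2/(4\Pr\mathcal D)$. If $A$ is free, the products $\zeta_w\zeta_x$ are orthonormal, so $\sum_Be_{AB}\le\frac12\E g^2$.

If $A$ is constrained, we may assume $s\ge4$. Then $4\Pr\mathcal D=2s/(s-1)$. The products of two and of four distinct signs have means $-1/(s-1)$ and $3/((s-1)(s-3))$. The sums $\sum_{x\ne w}\zeta_w\zeta_x$ are constant, so the covariance matrix of the $\zeta_w\zeta_x$ has the single non-zero eigenvalue
\[
1+\frac2{s-1}+\frac3{(s-1)(s-3)}=\frac{s(s-2)}{(s-1)(s-3)}.
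\]
Hence $\sum_Be_{AB}\le\frac{s-2}{2(s-3)}\E g^2$, which suffices for $s\ge6$.

For $s=4$ we have $\E g^2=\frac13\sum x_i^2$. A pair $B$ in the $i$th division has $e_{AB}=x_i^2/6$ and $\|F_{AB}f\|^2=(x_j-x_k)^2/6$, where $\{i,j,k\}=\{1,2,3\}$. If $S_A$ lies in one class, the six rates agree, and the terms $\|F_{AB}f\|^2$ sum to three times the terms $e_{AB}$. If $S_A$ has two nodes in each of two classes, then $\sum_Be_{AB}=x_i^2/3\le\frac23\E g^2$ for some $i$. Otherwise each division contributes at most one pair, and $\sum_Be_{AB}\le\frac12\E g^2$.
\end{proof}

\subsection{Proof of Theorem~\ref{relax}}

Expanding $\|Hf\|^2$, and using \eqref{overlap} and Lemma~\ref{disjoint}, gives
\begin{equation}\label{square}
\|Hf\|^2\ge\sum_A\rho_A\,\E\Bigl[\Bigl(\rho_A(1+\gamma_A)-\frac23\Bigr)(Q_Af)^2\Bigr].
\end{equation}
First set all rates to $1$. Then \eqref{square} and connectivity give $\mathrm{Var}f\le3\sum_A\|Q_Af\|^2$. The rates \eqref{rates} are at least $1/N$, so for them $\mathrm{Var}f\le3N\ip f{Hf}$.

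Apply Lemma~\ref{typ}(c) to all classes, with total failure probability $e^{-10\ell}$, and take $\Lambda$ large enough. Then $\rho_A(1+\gamma_A)\ge1$, except on constrained fibres with $s_A=4$ that contain an atypical graph. These fibres have six elements, so for each $A$ their total probability is at most $6e^{-10\ell}$. Put $f_t=e^{-tH}f$ and $u(t)=\ip{f_t}{Hf_t}$. Since $|f_t|\le e^\ell$, \eqref{square} yields
\[
u'(t)=-2\|Hf_t\|^2\le-\tfrac23u(t)+24N^2e^{-8\ell},\qquad u(0)\le N^2e^{2\ell}.
\]
Therefore $u(15\ell)\le37N^2e^{-8\ell}$, and $\mathrm{Var}f_{15\ell}\le111N^3e^{-8\ell}\le e^{-2\ell}$. \qed

\end{document}
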